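\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[dvipsnames]{xcolor}
\usepackage[margin=30mm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}
\setlist{topsep=0.5ex,itemsep=0ex,parsep=0.4ex}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newcommand{\defn}[1]{\textcolor{Maroon}{\emph{#1}}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\tn}{tn}
\DeclareMathOperator{\tcn}{tcn}
\DeclareMathOperator{\base}{base}
\DeclareMathOperator{\ctd}{\overline{td}}
\newcommand{\cchi}{\chi_{\star}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
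\newcommand{\Tower}[1]{T\langle{#1}\rangle}
\newcommand{\wt}[1]{\lVert{#1}\rVert}

\begin{document}

\noindent{\Large\bfseries\scshape The Clustered Chromatic Number\\ of Every Minor-Closed Class}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\emph{Abstract.} A graph class has \defn{clustered chromatic number} at most $k$ if its graphs can be $k$-coloured with monochromatic components of bounded size. We determine this number for every minor-closed class. For each $k$, the only obstructions are finitely many explicit families of graphs, built recursively from stars and paths. This proves the characterisation conjectured by Norin, Scott, Seymour and Wood. It follows that the clustered chromatic number of a proper minor-closed class is attained on a subclass with bounded pathwidth, and can be computed from the excluded minors.

\bigskip
\hrule
\bigskip

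\section{Introduction}

In clustered graph colouring, adjacent vertices may share a colour, provided that the monochromatic pieces stay small. Much of the work on this notion concerns graphs that exclude a minor~\cite{DEMW,DN17,EKKOS15,EO16,Liu24,LO18,LW,NSSW19,NSW}; an overview is given in~\cite{WoodSurvey}. Here we find the number of colours needed for each minor-closed class.

A \defn{$k$-colouring} of a graph $G$ is any map from $V(G)$ to $[k]:=\{1,\dots,k\}$. It has \defn{clustering} $\eta$ if no connected subgraph with more than $\eta$ vertices is monochromatic. The \defn{clustered chromatic number} $\cchi(\GG)$ of a class $\GG$ is the least $k$ for which some $\eta$ makes all graphs in $\GG$ $k$-colourable with clustering $\eta$. A class is \defn{minor-closed} if it contains all minors of its members, and \defn{proper} if it omits some graph. We write $\MM_H$ for the class of graphs with no $H$-minor.

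The following graphs need many colours. A \defn{word} is a finite sequence $\sigma$ of 1s and 2s, and its \defn{weight} $\wt\sigma$ is the sum of its letters. Words are concatenated by juxtaposition, and $1^q$ consists of $q$ copies of the letter 1. For $c\in\N=\{1,2,\dots\}$, the \defn{tower} $\Tower{\sigma,c}$ is defined recursively:
\begin{itemize}
\item The tower of the empty word has no vertices.
\item $\Tower{1\sigma,c}$ consists of one vertex, the \defn{root}, and $c$ disjoint copies of $\Tower{\sigma,c}$ complete to it.
\item $\Tower{2\sigma,c}$ consists of a path with $c$ edges, the \defn{spine}, and, for each spine edge $uv$, $c$ new disjoint copies of $\Tower{\sigma,c}$ complete to $\{u,v\}$.
\end{itemize}
For example, $\Tower{11,c}$ is a star, $\Tower{2,c}$ is a path, and $\Tower{1^h,c}$ is the closure of the complete $c$-ary tree of depth $h$. Decreasing $c$, changing a 2 to a 1, or deleting the last letter always yields a subgraph. The largest cliques of $\Tower{\sigma,c}$ have $\wt\sigma$ vertices.

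Every colouring of $\Tower{\sigma,2\eta}$ with clustering $\eta$ uses at least $\wt\sigma$ colours. Indeed, if the first letter is 1, then the colour of the root appears in at most $\eta-1$ of the attached copies. If the first letter is 2, then the ends of some spine edge have distinct colours, and these colours appear in at most $2\eta-2$ of the copies attached to that edge. Either way, induction applies to one of the other copies. So if we define the \defn{tower number} of a proper minor-closed class $\GG$ by
$$\tn(\GG):=\max\{\wt\sigma : \Tower{\sigma,c}\in\GG\text{ for all }c\in\N\},$$
then $\cchi(\GG)\geq\tn(\GG)$. Our main result is that equality always holds.

\begin{thm}
\label{Main}
For every proper minor-closed class $\GG$,
$$\cchi(\GG)=\tn(\GG).$$
\end{thm}

There are finitely many words of each weight, so Theorem~\ref{Main} follows from the next statement.

\begin{thm}
\label{Technical}
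For all $k,c\in\N$ there exists $\eta\in\N$ such that every graph either contains $\Tower{\sigma,c}$ as a minor for some word $\sigma$ of weight $k+1$, or is $k$-colourable with clustering $\eta$.
\end{thm}

Towers are a repackaging of a construction of Norin, Scott, Seymour and Wood \cite[Section~5]{NSSW19}. Their set $\XX_{1,c}$ consists of the path $P_{c+1}$ and the star $K_{1,c}$. For $k\geq2$, the graphs in $\XX_{k,c}$ arise in three ways:
\begin{itemize}
\item add a dominant vertex to $c$ disjoint copies of a graph in $\XX_{k-1,c}$;
\item for each $k$-clique of a graph in $\XX_{k-1,c}$, add a large stable set complete to it;
\item if $k\geq 3$, for each $(k-1)$-clique of a graph in $\XX_{k-2,c}$, add a long path complete to it.
\end{itemize}
Here `large' and `long' stand for explicit functions of $k$ and $c$, chosen so that no graph in $\XX_{k,c}$ is $k$-colourable with clustering $c$.

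\begin{conj}[\cite{NSSW19}]
\label{Conj}
A minor-closed class $\GG$ satisfies $\cchi(\GG)\leq k$ if and only if $\GG\cap\XX_{k,c}=\emptyset$ for some $c$.
\end{conj}

\begin{cor}
\label{ConjTrue}
Conjecture~\ref{Conj} is true.
\end{cor}

The case $k=2$ was proved in \cite{NSSW19}. As far as we know, every case with $k\geq3$ was open, even for classes with bounded pathwidth. To describe the other earlier results, let $\tcn(\GG)$ be the least $h$ such that $\Tower{1^h,c}\notin\GG$ for some $c$. Norin, Scott and Wood~\cite{NSW} showed that $\cchi(\GG)=\tcn(\GG)-1$ if $\GG$ has bounded treedepth, and that $\cchi(\GG)\leq2\tcn(\GG)-2$ if $\GG$ has bounded pathwidth. Liu~\cite{Liu24} showed that $\tcn(\GG)-1$ colours suffice for any proper minor-closed class if monochromatic components need only have bounded degree. With a theorem of Liu and Oum~\cite{LO18}, this locates $\cchi(\GG)$ within a factor of 3. Exact values were known for particular classes, notably graphs on a surface (Dvo\v{r}\'ak and Norin~\cite{DN17}), and $K_t$-minor-free and $K_{s,t}$-minor-free graphs (Dujmovi\'c, Esperet, Morin and Wood~\cite{DEMW}). Dvo\v{r}\'ak and Norin also solved the list colouring analogue, which has different obstructions, for classes with bounded treewidth.

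With Theorem~\ref{Main}, bounds of this kind can be read off from the towers. The first part of the next corollary is the Clustered Hadwiger Conjecture. The first two parts were proved in \cite{DEMW}, and the third was conjectured in \cite{NSSW19}. The \defn{connected treedepth} $\ctd(H)$ is the least $h$ such that $H$ is a subgraph of $\Tower{1^h,c}$ for some $c$.

\begin{cor}
For all $s,t\in\N$ and every non-null graph $H$,
$$\cchi(\MM_{K_t})\leq t-1,\qquad\cchi(\MM_{K_{s,t}})\leq s+1,\qquad\cchi(\MM_H)\leq2\ctd(H)-2.$$
\end{cor}

\begin{proof}
If $\wt\sigma\geq t$, then $\Tower{\sigma,c}$ contains $K_t$. If $\wt\sigma\geq s+2$, then the letters before the last have total weight at least $s$, so $\Tower{\sigma,c}$ contains $K_{s,c}$. If $\wt\sigma\geq2h-1$, then $\sigma$ has at least $h$ letters, so $\Tower{\sigma,c}$ contains $\Tower{1^h,c}$.
\end{proof}

Theorem~\ref{Main} also has the following general consequences.

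\begin{cor}
\label{General}
Let $\GG$ be a proper minor-closed class.
\begin{enumerate}[\rm(a)]
\item Some minor-closed subclass of $\GG$ with pathwidth less than $\cchi(\GG)$ has the same clustered chromatic number as $\GG$.
\item If $1\leq k<\cchi(\GG)$, then for infinitely many $n$ there is an $n$-vertex graph in $\GG$ all of whose $k$-colourings have a monochromatic component with $\Omega(n^{1/k})$ vertices.
\item $\cchi(\GG)$ is computable from a finite list of excluded minors for $\GG$.
\end{enumerate}
\end{cor}

To prove Theorem~\ref{Technical}, we repeatedly delete a set of bounded size. Each deletion leaves behind demands that certain cliques use few colours, and each demand is paid for by a tower minor in the deleted part. This bookkeeping, set up in Section~\ref{Demands}, is modelled on the labelled hyperedges of Liu~\cite{Liu24}. Two kinds of sets are deleted. The first is the middle of a long strip (Section~\ref{Strips}), which can be coloured afterwards with no monochromatic edge to the rest of the graph. The second is the inside of a flat wall (Section~\ref{Walls}). Here such edges may occur, but each vertex of the planar part has three colours to choose from. We coordinate these choices, over all the walls at once, using asymptotic dimension. Section~\ref{Finding} shows that one of the two deletions is always available. Corollaries~\ref{ConjTrue} and~\ref{General} are proved in Section~\ref{Consequences}.

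%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Demands}
\label{Demands}

For a set $X$ of vertices, $N(X)$ is the set of vertices outside $X$ with a neighbour in $X$, and $N[X]:=X\cup N(X)$. We call $X$ \defn{connected} if it induces a non-null connected subgraph, and we identify components with their vertex sets. Two disjoint sets are \defn{adjacent} if an edge joins them. A \defn{model} of a graph $H$ consists of disjoint connected \defn{branch sets}, one for each vertex of $H$, such that adjacent vertices have adjacent branch sets.

Fix $k,c\in\N$ until the end of Section~\ref{Finding}. All constants may depend on $k$ and $c$, and we write $\Tower\sigma$ for $\Tower{\sigma,c}$. A graph is \defn{clean} if it has no $\Tower\sigma$-minor with $\wt\sigma=k+1$, and hence none with $\wt\sigma\geq k+1$. Let $t:=|V(\Tower{1^{k+1}})|$, so that clean graphs are $K_t$-minor-free.

A \defn{demand} in a graph $H$ is a pair $(X,\sigma)$, where $X$ is a possibly empty clique and $\sigma$ is a non-empty word. It \defn{meets} a set $U$ if $X\cap U\neq\emptyset$. A $k$-colouring $\phi$ \defn{satisfies} a pair $(X,\sigma)$ if
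$$|\phi(X)|\leq k-\wt\sigma.$$
A \defn{system} $(H,\DD)$ is a graph $H$ with a finite set $\DD$ of demands. Its \defn{realisation} $H^\DD$ is obtained from $H$ by adding, for each $(X,\sigma)\in\DD$, $c$ new disjoint copies of $\Tower\sigma$ complete to $X$. These are the \defn{pendant copies} of the demand. The system is \defn{clean} if $H^\DD$ is clean. In that case every demand $(X,\sigma)$ has $\wt\sigma\leq k$. Moreover, $\wt\sigma\leq k-1$ if $X\neq\emptyset$, since a vertex of $X$ and the pendant copies form $\Tower{1\sigma}$. Thus a constant colouring satisfies every demand of a clean system.

Let $U\subseteq V(H)$ and $Y\subseteq V(H)\setminus U$, and let $\tau$ be a non-empty word. Let $\widehat U$ be the subgraph of $H^\DD$ induced by $U$ and the pendant copies of the demands that meet $U$. A \defn{$(Y,\tau)$-gadget} in $\widehat U$ consists of $c$ disjoint models of $\Tower\tau$ in $\widehat U$, in which every branch set is adjacent in $H^\DD$ to every vertex of $Y$.

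For $s\in\N$, a set $U$ with $1\leq|U|\leq s$ is \defn{$s$-reducible} if there are a set $S\subseteq U$ and a finite set $\NN$ of such pairs $(Y,\tau)$ with the following two properties.
\begin{enumerate}[(R1)]
\item $\widehat U$ contains pairwise disjoint gadgets, consisting of $|Y|+1$ $(Y,\tau)$-gadgets for each $(Y,\tau)\in\NN$.
\item Suppose that at most two colours are forbidden at each vertex of $S$. Then every $k$-colouring of $H-U$ that satisfies all pairs in $\NN$ extends to a $k$-colouring of $H$ such that:
\begin{itemize}
\item every demand that meets $U$ is satisfied;
\item no vertex of $S$ has a forbidden colour;
\item for every monochromatic edge $uv$ with $u\in U$, both $u$ and $v$ have degree at most $s$ in $H$, and either $u\in S$ or $v\in U$.
\end{itemize}
\end{enumerate}

The next lemma is proved in Sections~\ref{Strips}--\ref{Finding}.

\begin{lem}
\label{Key}
There exists $s\in\N$ such that every clean system $(H,\DD)$ with $|V(H)|>s$ has an $s$-reducible set.
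\end{lem}

The forbidden colours come from the theorem of Bonamy, Bousquet, Esperet, Groenland, Liu, Pirot and Scott that proper minor-closed classes have asymptotic dimension at most 2. In a graph $F$, an \defn{$r$-component} of a set $V\subseteq V(F)$ is a maximal subset of $V$ whose vertices can be reached from each other, within the subset, by steps of $F$-distance at most $r$. Say $V$ is \defn{$(r,D)$-bounded} if any two vertices in the same $r$-component are at distance at most $D$ in $F$.

\begin{thm}[\cite{BBEGLPS}]
\label{Asdim}
For all $t,r\in\N$ there exists $D$ such that the vertex set of every $K_t$-minor-free graph is the union of three $(r,D)$-bounded sets.
\end{thm}

The following extension uses a standard argument of Ostrand~\cite{Ostrand}; see also~\cite{BDLM}.

\begin{lem}
\label{Ostrand}
For all $m,r\in\N$ there exists $D$ such that every $K_t$-minor-free graph has $(r,D)$-bounded sets $V_1,\dots,V_m$, with each vertex in at least $m-2$ of them.
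\end{lem}

\begin{proof}
Empty sets work for $m\leq2$, and $m=3$ is Theorem~\ref{Asdim}. Let $m\geq3$, and take $(3r,D)$-bounded sets $X_1,\dots,X_m$ with each vertex in at least $m-2$ of them. For $i\in[m]$, the set $V_i$ of vertices at distance at most $r$ from $X_i$ is $(r,D+2r)$-bounded. Let $V_{m+1}$ be the set of vertices in exactly $m-2$ of $V_1,\dots,V_m$. Then each vertex is in at least $m-1$ of the $m+1$ sets. A vertex of $V_{m+1}$ lies in $X_i$ if and only if it lies in $V_i$. So two vertices of $V_{m+1}$ at distance at most $r$ lie in the same sets $X_i$. As $m-2\geq1$, each $r$-component of $V_{m+1}$ is contained in some $X_i$. Hence $V_{m+1}$ is $(r,D)$-bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Technical}, assuming Lemma~\ref{Key}]
Let $G$ be clean, and let $(H_1,\DD_1):=(G,\emptyset)$. Suppose that $(H_i,\DD_i)$ is a clean system with more than $s$ vertices. Take an $s$-reducible set $U_i$, with associated sets $S_i$ and $\NN_i$. Obtain $H_{i+1}$ from $H_i-U_i$ by making $Y$ a clique for each $(Y,\tau)\in\NN_i$. Let $\DD_{i+1}$ consist of $\NN_i$ and the demands in $\DD_i$ that do not meet $U_i$.

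The new realisation is a minor of the old one. Indeed, for each $(Y,\tau)\in\NN_i$, take one model from each of $|Y|$ of the gadgets in (R1), and contract these models into distinct vertices of $Y$. This makes $Y$ a clique, and the remaining gadget supplies the pendant copies. So the new system is clean. Stop on reaching a graph $H_m$ with at most $s$ vertices. Put $U_m:=V(H_m)$, $S_m:=\emptyset$ and $S:=\bigcup_iS_i$. Note that $G[V(H_i)]\subseteq H_i$ for each $i$.

Let $F$ be the spanning subgraph of $G$ formed by the edges $uv$ such that, for some $i$, both $u$ and $v$ are vertices of degree at most $s$ in $H_i$. If $i$ is the first index for which $v$ has degree at most $s$ in $H_i$, then every $F$-neighbour of $v$ is an $H_i$-neighbour of $v$. So $F$ has maximum degree at most $s$. Apply Lemma~\ref{Ostrand} to $F$ to obtain $(s+1,D)$-bounded sets $V_1,\dots,V_k$. Forbid colour $\gamma$ at $v\in S$ if $v\notin V_\gamma$. At most two colours are forbidden at each vertex.

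Give $H_m$ a constant colouring, and extend it to $U_{m-1},\dots,U_1$ in turn using (R2). The colouring of each $H_i$ satisfies all of $\DD_i$, so the next extension is possible. Consider a monochromatic edge $uv$ of $G$, with $u\in U_i$, $v\in U_j$ and $i\leq j$. It is an edge of $H_i$. So $uv\in E(F)$, and either $u\in S$ or $i=j$.

Let $M$ be a monochromatic component of $G$ with colour $\gamma$. All its edges are in $F$. Each component of $G[M\setminus S]$ lies in a single set $U_i$, and so has at most $s$ vertices. We may therefore assume that $M\cap S\neq\emptyset$. Then $M\cap S$ lies in one $(s+1)$-component of $V_\gamma$, and every vertex of $M$ is at $F$-distance at most $s$ from $M\cap S$. Thus $M$ lies in a ball of radius $D+s$ in $F$, and $|M|\leq(s+1)^{D+s}$.
\end{proof}

We build gadgets with the following lemma.

\begin{lem}
\label{Tracks}
Let $q\geq0$ and $n:=(c+q)c^q$, and let $\tau$ be a non-empty word. Suppose that $\widehat U$ contains connected sets $R_{i,p}$ $(i\in[q],\,p\in[n])$ and models $M_1,\dots,M_n$ of $\Tower\tau$, all pairwise disjoint. Suppose that $R_{i,p}$ is adjacent to $R_{i,p+1}$ for all $i\in[q]$ and $p<n$, and that every branch set of each $M_p$ is adjacent to each of $R_{1,p},\dots,R_{q,p}$ and to every vertex of $Y$. Then the union of these sets and models contains a $(Y,1^q\tau)$-gadget.
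\end{lem}

\begin{proof}
Divide $[n]$ into $c^q$ intervals of length $c+q$, indexed by $[c]^q$ in lexicographic order. For $\pi\in[c]^q$ and $i\in[q]$, let $R'_{i,\pi}$ be the union of the sets $R_{i,p}$ with $p$ in interval $\pi$, together with the $i$-th model of that interval. For fixed $\pi$, these $q$ sets are connected and pairwise adjacent. Each is adjacent to every vertex of $Y$, and to every branch set of the $c$ unused models of the interval. For $i\in[q]$ and $\pi'\in[c]^i$, the union of the sets $R'_{i,\pi}$ over all $\pi$ with prefix $\pi'$ is connected. Use these unions as the branch sets at depth $i$. With the unused models, they form $c$ models of $\Tower{1^q\tau}$, as required.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Strips}
\label{Strips}

A \defn{chain} of length $m$ and order $p$ in a graph $H$ is a sequence $C_1\subsetneq\dots\subsetneq C_m$ of vertex sets with $|N(C_x)|\leq p$ for each $x$. This section shows that a long chain of small sets yields a reducible set. The reduction refines the island reduction of Dvo\v{r}\'ak and Norin~\cite{DN17} (islands originate in~\cite{EO16}), and the preliminary tidying of the chain follows theirs. Moving tokens along a linkage is also a known technique; see~\cite{FKMPW}. The additional point here is the choice of monochromatic blocks at the ends of the strip.

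Every path from $N(C_1)$ to $N(C_m)$ starts in $N[C_x]$ and ends outside $C_x$, and so meets $N(C_x)$. A chain is \defn{linked} if, for some $p'\geq 0$, every set $N(C_x)$ has size $p'$ and there are $p'$ disjoint paths from $N(C_1)$ to $N(C_m)$.

\begin{lem}
\label{Linked}
Every chain of length $m^{p+1}$ and order $p$ gives a linked chain of length $m$ and order $p$, whose sets are contained in the largest set of the original chain.
\end{lem}

\begin{proof}
We use induction on $p$. The case $p=0$ is trivial. For $p\geq1$, divide the chain into $m^p$ consecutive chains of length $m$, and assume that none is linked. Let $C$ and $C'$ be the first and last sets of one of them. There are no $p$ disjoint paths from $N(C)$ to $N(C')$, so by Menger's Theorem some set $Z$ with $|Z|<p$ meets all such paths. Add to $C$ every vertex reachable from $N(C)\setminus Z$ in $H-Z$. The resulting set $C''$ satisfies $C\subseteq C''\subseteq C'$ and $N(C'')\subseteq Z$. These sets form a chain of length $m^p$ and order $p-1$, and induction applies.
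\end{proof}

\begin{lem}
\label{Strip}
For every $p\in\N$ there exists $m\in\N$ such that, for all $s$, if a clean system $(H,\DD)$ has a chain $C_1,\dots,C_m$ of order $p$ with $|N[C_m]|\leq s$, then it has an $s$-reducible set.
\end{lem}

\begin{proof}
We shorten the chain several times. By taking $m$ large in terms of $p$, we can make the final chain as long as we need.

By Lemma~\ref{Linked}, we may assume that the chain is linked, by paths $P_1,\dots,P_{p'}$. Each $P_i$ has exactly one vertex $\ell_{x,i}$ in $N(C_x)$. The earlier vertices of $P_i$ are in $C_x$, and the later ones are outside $N[C_x]$. By Ramsey's Theorem, we may assume that for each $i$ the vertices $\ell_{x,i}$ are all distinct or all equal. Say they are distinct exactly for $i\in[d]$, where possibly $d=0$, and call $P_1,\dots,P_d$ the \defn{rails}. Then $N(C_x)=I\cup L_x$, where $I$ does not depend on $x$, and the sets $L_x:=\{\ell_{x,1},\dots,\ell_{x,d}\}$ are pairwise disjoint.

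For $x<y$, define the \defn{slice} $B_{xy}:=C_y\setminus N[C_x]$. Then $L_x\subseteq C_y$ and $N(B_{xy})\subseteq I\cup L_x\cup L_y$. For $x<y<z$, the slice $B_{xz}$ is the disjoint union of $B_{xy}$, $L_y$ and $B_{yz}$, and every path in $H-I$ from $L_x$ to $L_z$ meets $L_y$. After discarding every second set of the chain, we therefore have the following for all $x<y$:
\begin{itemize}
\item[$(*)$] $B_{xy}$ is non-empty and meets each rail in a non-empty subpath; $L_x$ and $L_y$ are not adjacent; and every component of $H[B_{xy}]$ adjacent to both $L_x$ and $L_y$ meets a rail.
\end{itemize}
For each slice, take the union of the components of $H[B_{xy}]$ that meet a rail. Partition it into $d$ connected \defn{cells}, with the $i$-th cell containing $V(P_i)\cap B_{xy}$. The $i$-th cell is adjacent to $\ell_{x,i}$ and $\ell_{y,i}$.

The \defn{trace} on $B_{xy}$ of a demand $(X,\sigma)$ consists of $\sigma$, the set $X\cap(I\cup L_x\cup L_y)$, and the indices of the cells that $X$ meets. Here and below, a vertex of $L_x\cup L_y$ is recorded by its side and the index of its rail. The \defn{type} of $B_{xy}$ records:
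\begin{enumerate}[(T1)]
\item for each $i\in[d]$, the neighbours of the $i$-th cell in $I\cup L_x\cup L_y$;
\item the sets $Y\subseteq I$ such that some connected subset of $B_{xy}$ is adjacent to every vertex of $Y$;
\item the set of traces of the demands that meet $B_{xy}$.
\end{enumerate}
The number of types is bounded in terms of $p$ and $k$. By Ramsey's Theorem, we may pass to a subchain, relabelled $C_0,\dots,C_n$, in which all slices have the same type. Write $B_x$ for the slice between $C_{x-1}$ and $C_x$, and $K_{x,i}$ for its $i$-th cell. No two of $B_1,\dots,B_n$ are adjacent, so each demand meets at most one of them.

Obtain $U$ from $B_{0n}$ by removing each component of $H[B_1]$ that meets no rail and is adjacent to $L_0$, and each component of $H[B_n]$ that meets no rail and is adjacent to $L_n$. By $(*)$, the removed components have no neighbours in $U$. So $N(U)\subseteq I\cup L_0\cup L_n$. The set $U$ is non-empty, and $|N[U]|\leq s$. Call the cells of $B_1$ and $B_n$ the \defn{end cells}, and call the rest of $U$ the \defn{bulk}. The bulk has no neighbours in $L_0\cup L_n$.

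Let $\Sigma$ be the graph on $[d]$ in which distinct $i$ and $j$ are adjacent if $\ell_{0,i}$ is adjacent to $K_{1,j}$ and $\ell_{0,j}$ is adjacent to $K_{1,i}$. For each component $\Theta$ of $\Sigma$, call $\bigcup_{i\in\Theta}K_{1,i}$ a \defn{block}. Define the blocks in $B_n$ in the same way, using $L_n$ and the cells $K_{n,i}$. Everything said below about the end $B_1$ applies symmetrically to $B_n$.

Let $S:=\emptyset$, and let $\NN$ consist of the following pairs.
\begin{enumerate}[(N1)]
\item $(N(Q)\cap I,\,1)$ for each component $Q$ of the bulk.
\item $(N(K)\cap I,\,1^{q-1}2)$ for each block $K$, where $q:=|N(K)\cap(L_0\cup L_n)|\geq1$.
\item $(X\cap I,\,1\sigma)$ for each demand $(X,\sigma)$ that meets $U$ but meets no end cell.
\item One pair for each demand $(X,\sigma)$ that meets an end cell, say of $B_1$. Let $\Pi$ be the set of indices $i$ such that $X$ meets $K_{1,i}$. Let $\Lambda$ be the set of indices $i$ such that $X$ contains $\ell_{0,i}$ or $\ell_{1,i}$. Let $q:=|\Pi\cup\Lambda|$. The pair is $(X\cap I,\,1^q\sigma)$ if $\Pi\cap\Lambda=\emptyset$, and $(X\cap I,\,1^{q-1}2\sigma)$ otherwise.
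\end{enumerate}

\subsubsection*{Extending the Colouring}

Consider a $k$-colouring of $H-U$ that satisfies $\NN$. By (N1), the neighbours outside $U$ of a bulk component use at most $k-1$ colours. By (N2), the neighbours outside $U$ of a block use at most $(k-q-1)+q=k-1$ colours. Give each bulk component and each block a single colour that is absent from its neighbours outside $U$. No monochromatic edge leaves $U$, so for (R2) it remains to check the demands.

If $(X,\sigma)$ is as in (N3), then $X\setminus I$ is a clique in the bulk, and so is monochromatic. Thus $X$ uses at most $(k-\wt\sigma-1)+1$ colours.

Let $(X,\sigma)$ be as in (N4). Then $X\setminus I$ is contained in the union of $L_0$, $L_1$ and the cells of $B_1$, and it does not meet both $L_0$ and $L_1$. If $\Pi\cap\Lambda=\emptyset$, then $X\setminus I$ uses at most $|\Pi|+|\Lambda|=q$ colours, as required. Otherwise we must show that it uses at most $q+1$ colours. If $X$ meets $L_1$, then $X\cap L_1$ is a clique in the bulk, so $X\setminus I$ uses at most $|\Pi|+1\leq q+1$ colours. If $X$ meets $L_0$, then $\Pi\cap\Lambda$ is a clique of $\Sigma$, because $X$ is a clique of $H$. So the cells indexed by $\Pi\cap\Lambda$ lie in one block, and $X\setminus I$ uses at most $|\Lambda|+1+|\Pi\setminus\Lambda|=q+1$ colours. This proves (R2).

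\subsubsection*{Building the Gadgets}

We show that, for some $n_0$ depending only on $p$ and $c$, each pair $(Y,\tau)\in\NN$ has a gadget within any $n_0$ consecutive slices among $B_2,\dots,B_{n-1}$. The gadget uses only these slices, the sets $L_x$ that border them, and pendant copies of demands that meet these slices. Since $|Y|\leq p$ and $\wt\tau\leq k+p+1$, the number of gadgets required by (R1) is bounded in terms of $p$ and $k$. So (R1) follows once $n$ is large enough.

\smallskip\noindent\emph{Pairs from (N1).} Since $Q\subseteq B_{0n}$, by (T2) every $B_x$ contains a connected set adjacent to every vertex of $Y$. Take $c$ of these sets.

\smallskip\noindent\emph{Pairs from (N2).} Let $K=\bigcup_{i\in\Theta}K_{1,i}$. Let $\Theta^+\supseteq\Theta$ be the set of the $q$ indices $i$ such that $\ell_{0,i}$ is adjacent to $K$. Place a token on each element of $\Theta^+$, and go through the slices from left to right. At slice $B_x$, either do nothing, or swap the tokens on the ends of one edge of $\Sigma[\Theta]$. A token that is on $i$ before this step and on $j$ after it \defn{collects} $\{\ell_{x-1,i}\}\cup K_{x,j}$. This set is connected by (T1). It is adjacent to $\ell_{x,j}$, which the same token collects in the next step. So in any sequence of consecutive steps, the tokens collect disjoint connected sets.

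Call one of the tokens on $\Theta$ the \defn{runner}. A \defn{tour} consists of one step in which nothing moves, followed by at most $2d$ swaps, each involving the runner, that take it through every element of $\Theta$. During a tour, the runner collects a cell with index $j$ for every $j\in\Theta$. By (T1), its set is adjacent to every vertex of $Y$, and to the set of every token on $\Theta^+\setminus\Theta$, since these tokens never move. The runner also swaps with every other token on $\Theta$, because such a token stays in place until the runner arrives. In that step the runner collects some $K_{x,j}$ while the other token collects $\ell_{x-1,j}$, so their sets are adjacent too.

Thus, over $c+1$ consecutive tours, the runner collects a model of the path $\Tower2$. Each branch set is adjacent to every vertex of $Y$, and to the sets collected during these tours by the other $q-1$ tokens. Repeat this, and apply Lemma~\ref{Tracks} to obtain a $(Y,1^{q-1}2)$-gadget.

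\smallskip\noindent\emph{Pairs from (N3).} The demand meets $B_{0n}$. By (T3), every $B_x$ meets a demand $(X',\sigma)$ with $X'\cap I=Y$. A vertex of $X'\cap B_x$ and the pendant copies form a copy of $\Tower{1\sigma}$ complete to $Y$. Take $c$ of these copies.

\smallskip\noindent\emph{Pairs from (N4).} By (T3), every $B_x$ meets a demand whose trace equals the trace of $(X,\sigma)$ on $B_1$. Choose one in every second slice, and call their cliques $X_1,X_2,\dots$. For $i\in\Pi\cup\Lambda$, let \defn{track} $i$ be the sequence
$$\{\ell_{0,i}\},\;K_{1,i},\;\{\ell_{1,i}\},\;K_{2,i},\;\dots$$
of connected sets, in which consecutive terms are adjacent. Each $X_r$ meets two consecutive terms of track $i$ if $i\in\Pi\cap\Lambda$, and one term otherwise. These terms precede the terms met by $X_{r+1}$.

Suppose that $\Pi\cap\Lambda=\emptyset$. Cut each of the $q$ tracks into consecutive segments, with the $r$-th segment meeting $X_r$. Apply Lemma~\ref{Tracks}, taking $M_r$ to be a pendant copy of $(X_r,\sigma)$.

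Now suppose that there exists $j\in\Pi\cap\Lambda$. Group the demands into batches of $c$ consecutive ones. For each batch, take the part of track $j$ from the first to the last term met by the batch, and cut it between the two terms met by each demand. The $c+1$ resulting segments, with the pendant copies of the batch, form a model of $\Tower{2\sigma}$. Cut each of the other $q-1$ tracks into consecutive segments, one for each batch, containing the terms that the batch meets. Every branch set of the model meets or is complete to a clique $X_r$ of its batch. It is therefore adjacent to every vertex of $Y$ and to these $q-1$ segments. Lemma~\ref{Tracks} gives a $(Y,1^{q-1}2\sigma)$-gadget.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Walls}
\label{Walls}

The \defn{elementary $r$-wall} is obtained from the grid with $r$ rows and $2r$ columns by deleting alternate vertical edges to form a brick pattern, and then deleting the two vertices of degree 1. An \defn{$r$-wall} is a subdivision of this graph. It has $r$ disjoint \defn{rows} and $r$ disjoint zigzag \defn{columns}, and each row meets each column in a path. Its \defn{pegs} are the vertices that have degree 2 in the elementary wall. Every row contains a peg. Any $\rho\geq3$ consecutive rows and $\rho$ consecutive columns determine a \defn{subwall} $W$ of \defn{size} $\rho$. Its \defn{perimeter} is the unique cycle in the union of the first and last of these rows and columns. We write $W^{+i}$ for the subwall with $i$ more rows or columns on each of the four sides, if it exists.

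We use the linear grid theorem of Demaine and Hajiaghayi, stated for walls. We also use the Flat Wall Theorem of Robertson and Seymour~\cite{RS13}, in the linear form proved by Kawarabayashi, Thomas and Wollan. As usual, $\tw$ denotes treewidth, and a \defn{separation} of a graph is a pair $(V_1,V_2)$ of sets covering its vertices with no edge between $V_1\setminus V_2$ and $V_2\setminus V_1$. Its \defn{order} is $|V_1\cap V_2|$.

\begin{thm}[\cite{DH08}]
\label{Grid}
For every $t$ there exists $\kappa$ such that, for all $r\geq3$, every $K_t$-minor-free graph with treewidth at least $\kappa r$ contains an $r$-wall.
\end{thm}

\begin{thm}[\cite{KTW18}]
\label{Flat}
For every $t$ there exists $\kappa\in\N$ with the following property. Let $r\geq3$, and let $H$ be a $K_t$-minor-free graph that contains a $\kappa r$-wall. Then there are a set $A\subseteq V(H)$ with $|A|\leq\kappa$, a separation $(B',B)$ of $H-A$, and an $r$-wall in $H[B]$ whose pegs lie in $Z:=B\cap B'$. Moreover, $H[B]$ can be turned into a graph drawn in a disc with $Z$ on the boundary by repeating the following operation: take a separation $(V_1,V_2)$ of order at most $3$ with $Z\subseteq V_1$, delete $V_2\setminus V_1$, and make $V_1\cap V_2$ a clique.
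\end{thm}

Given $B_0\subseteq B\subseteq V(H)$, call the components of $H[B\setminus B_0]$ \defn{flaps}, and call the neighbours of a flap in $B_0$ its \defn{attachments}. The \defn{torso} is obtained from $H[B_0]$ by making the attachments of each flap a clique.

\begin{lem}
\label{Frame}
There exists $\alpha\in\N$ such that, for all $r\geq3$, every $K_t$-minor-free graph $H$ with $\tw(H)\geq\alpha r$ has disjoint vertex sets $A$ and $B$ with $|A|\leq\alpha$, and sets $Z\subseteq B_0\subseteq B$, such that:
\begin{enumerate}[\rm(F1)]
\item $N(B\setminus Z)\subseteq A\cup Z$;
\item every flap has at most three attachments;
\item the torso $J$ has a plane drawing with $Z$ on the outer face;
\item every clique $X$ of $J$ has $|X|\leq3$, and $J$ contains $|X|$ disjoint paths from $X$ to $Z$;
\item $J$ contains an $r$-wall whose outer face, in this drawing, is bounded by its perimeter.
\end{enumerate}
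\end{lem}

\begin{proof}
Let $r'$ be a sufficiently large constant multiple of $r$. For suitable $\alpha$, Theorems~\ref{Grid} and~\ref{Flat} give $A$, $B$, $Z$ and an $r'$-wall $W$, and (F1) holds. Throughout the operations in Theorem~\ref{Flat}, each component of the subgraph of $H$ induced by the deleted vertices has at most three neighbours in the current graph, and they form a clique. Hence some set $B_0$ with $Z\subseteq B_0\subseteq B$ satisfies (F2) and (F3). Choose a minimal one.

There is no set $D\subseteq B_0\setminus Z$, connected in $J$, such that $N_J(D)$ is a triangle or has at most two vertices. Otherwise, removing $D$ from $B_0$ would create one new flap, with attachments $N_J(D)$. The new torso would be $J-D$ with at most one extra edge, which can be drawn along a path through $D$. This contradicts minimality.

If $J$ contained $K_4$, then one of its vertices would be drawn inside the triangle formed by the others, and would lie in such a set $D$. If a clique $X$ had no $|X|$ disjoint paths to $Z$, then by Menger's Theorem a set of at most two vertices would cut off such a set $D$. So (F4) holds.

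For each row and each column of $W$, consider the vertices of their union that lie in $B_0$. This set contains a peg, and is connected in $J$, since the attachments of a flap form a clique. For the same reason, any two of these sets intersect or are adjacent in $J$. Any set of fewer than $r'$ vertices misses one of them. They thus form a bramble of order at least $r'$, so $\tw(J)\geq r'-1$; see~\cite{ST93}. Since $J$ is planar, Theorem~\ref{Grid} gives a $2r$-wall in $J$. This wall is a subdivision of a 3-connected graph, so its faces are bounded by its bricks and its perimeter. At most one brick bounds its outer face, and a subwall of size $r$ not containing that brick satisfies (F5).
\end{proof}

A \defn{piece} of a graph $H$ is a pair $(V,\partial)$ with $\partial\subseteq V\subseteq V(H)$ and $N(V\setminus\partial)\subseteq\partial$.

\begin{lem}
\label{Wall}
There exists $\lambda\in\N$ such that, for all $s$, if a clean system $(H,\DD)$ has a piece $(V,\partial)$ with $|V|\leq s$ and $\tw(H[V])\geq\lambda\sqrt{|\partial|+1}$, then it has an $s$-reducible set.
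\end{lem}

\begin{proof}
With $\alpha$ from Lemma~\ref{Frame}, define
$$p:=\alpha+3\cdot2^{\alpha+k+1},\qquad n:=(p+1)(\alpha+1)(c+1)^3,\qquad\rho_0:=3,\qquad\rho_{i+1}:=n(\rho_i+8).$$
Let $\rho:=\rho_{p+1}$ and $\lambda:=2\alpha(\rho+4)$. Apply Lemma~\ref{Frame} to $H[V]$ with $r:=(\rho+4)\lceil\sqrt{|\partial|+1}\,\rceil$. All subwalls below are subwalls of the wall in (F5).

For a subwall $W$, let $S(W)$ be the set of vertices of $J$ in the closed disc bounded by the perimeter of $W$. Let $U(W)$ be the union of $S(W)$ and all flaps with an attachment in $S(W)$. If $W^{+1}$ exists, then the disc of $W$ is in the interior of the disc of $W^{+1}$. So $S(W)$ is disjoint from $Z$, and its neighbours in $J$ lie in $S(W^{+1})$. In particular, all attachments of the flaps in $U(W)$ lie in $S(W^{+1})$. By (F1), all neighbours of $U(W)$ in $H[V]$ lie in $A\cup U(W^{+1})$.

There are more than $|\partial|$ subwalls $W$ of size $\rho$ for which the discs of the subwalls $W^{+2}$ are pairwise disjoint. Their sets $U(W^{+1})$ are pairwise disjoint. So one of them, say $W_0$, has $U(W_0^{+1})\cap\partial=\emptyset$. Hence
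\begin{equation}
\label{Light}
N_H[U(W_0)]\subseteq A\cup U(W_0^{+1}),\quad\text{and}\quad\deg_H(v)\leq s\text{ for all }v\in U(W_0^{+1}).
\end{equation}

Consider a demand $(X,\sigma)$ that meets $U(W)$, where $W$ is a subwall of $W_0$. By \eqref{Light}, $X\setminus A$ is a clique of $H[B]$, so it meets at most one flap. Let $\base(X)$ be the set of attachments of this flap, or $X\setminus A$ if there is no such flap. Then $\base(X)$ is a clique of $J$ that contains $X\cap B_0$ and meets $S(W)$. Define
$$j(X):=\min\{|X\cap B_0|+1,\;|\base(X)|\}\in\{1,2,3\}.$$
The \defn{profile} of $W$ is the set consisting of the vertices of $N(U(W))\cap A$ and the triples $(X\cap A,\sigma,j(X))$ for the demands $(X,\sigma)$ that meet $U(W)$. A profile has at most $p$ elements, and it can only shrink on passing to a subwall.

We now find a homogeneous subwall, as in \cite{RS13}. Start at $W_0$. While the current subwall, of size $\rho_{i+1}$, has a subwall of size $\rho_i$ with a smaller profile, move to that subwall. After at most $p$ moves, we reach a subwall $W$ of size $\rho_{h+1}$, for some $h\geq0$, all of whose subwalls of size $\rho_h$ have the same profile as $W$.

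Let $S:=S(W)$, $U:=U(W)$ and $Y_0:=N(U)\cap A$. Let $\tau_1$, $\tau_2$ and $\tau_3$ be the words $1$, $2$ and $12$, so that $\wt{\tau_j}=j$. Let $\NN$ consist of $(Y_0,\tau_3)$, and of $(Y,\tau_j\sigma)$ for each triple $(Y,\sigma,j)$ in the profile of $W$.

\subsubsection*{Extending the Colouring}

Consider a $k$-colouring of $H-U$ that satisfies $\NN$. Call a colour \defn{free} if it does not appear on $Y_0$. There are at least three free colours. Give each vertex of $S$ a free colour that is not forbidden at it.

Each flap $K\subseteq U$ now gets a single colour. If its attachments have pairwise distinct colours, use the colour of an attachment in $S$. Otherwise its attachments use at most two colours, and we use a free colour different from these. In both cases, the colour of $K$ is free and differs from the colour of each attachment outside $S$. Also, the number of colours on $K$ and its attachments is at most the number of attachments.

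It follows that $X\setminus A$ uses at most $j(X)$ colours, for every demand $(X,\sigma)$ that meets $U$. Since $X\cap A$ uses at most $k-j(X)-\wt\sigma$ colours, the demand is satisfied. Now let $uv$ be a monochromatic edge with $u\in U$. Its colour is free, so $v\notin A$. By \eqref{Light}, $u$ and $v$ have degree at most $s$. If $u\notin S$, then $u$ is in a flap, and $v$ is in the same flap or is an attachment in $S$. So $v\in U$. This proves (R2).

\subsubsection*{Building the Gadgets}

Choose subwalls $W_1,\dots,W_n$ of size $\rho_h$, from left to right on the same rows, such that the subwalls $W_i^{+4}$ lie in $W$, use disjoint sets of columns, and avoid the bottom row of $W$. Let $S_i:=S(W_i^{+4})$. By (F4), every vertex of $S_i$ has a path in $J$ to $Z$, and hence a path within $S_i$ to the perimeter of $W_i^{+4}$. So $J[S_i]$ is connected.

Fix a row $R$ used by $W_1,\dots,W_n$, and a column $Q_i$ used by $W_i$. Let $x_i$ and $y_i$ be the first and last vertices of $R$ in $S_i$. Let $z_i$ be the last vertex of $Q_i$ in $S_i$, going downwards. The \defn{links} are the subpaths of $R$ from $y_i$ to $x_{i+1}$. The \defn{comb} is the tree formed by the subpaths of $Q_i$ from $z_i$ to the bottom row of $W$, together with the subpath of that row joining them. The links and the comb are pairwise disjoint, lie in $J[S]$, and meet $S_i$ only within $\{x_i,y_i,z_i\}$.

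Property (R1) asks for at most $(p+1)(\alpha+1)$ gadgets. Allot $(c+1)^3$ consecutive subwalls $W_i$ to each. For each allotted $W_i$, we choose a forest $\Gamma_i$ in $J[S_i]$. If $W_i$ is allotted to $(Y_0,\tau_3)$, let $\Gamma_i$ be a spanning tree of $J[S_i]$.

Suppose that $W_i$ is allotted to the pair arising from a triple $(Y,\sigma,j)$. By homogeneity, some demand $(X_i,\sigma)$ with $X_i\cap A=Y$ and $j(X_i)=j$ meets $U(W_i)$. Since $\base(X_i)\subseteq S(W_i^{+1})$, the demands chosen for different $i$ are distinct, as are the flaps they meet. Choose a set $\overline X_i$ of size $j$ with $X_i\cap B_0\subseteq\overline X_i\subseteq\base(X_i)$. If $j=1$, let $\Gamma_i$ be the single vertex of $\overline X_i$. If $j\geq2$, let $\Gamma_i$ consist of $j$ disjoint paths in $J[S_i]-(\base(X_i)\setminus\overline X_i)$ from $\overline X_i$ to the first $j$ of the vertices $x_i,y_i,z_i$.

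To see that these paths exist, consider the perimeters of $W_i^{+2}$, $W_i^{+3}$ and $W_i^{+4}$, which are three disjoint cycles avoiding $\base(X_i)$. Apply (F4) to $\base(X_i)$, keep the $j$ paths that start in $\overline X_i$, and stop them on first reaching the outermost cycle. Each of them meets all three cycles. Along $R$ and $Q_i$ there are also three disjoint paths in $J[S_i]-\base(X_i)$, starting at $x_i$, $y_i$ and $z_i$, that each meet all three cycles. Keep the first $j$ of these. A set of fewer than $j$ vertices misses one path of each kind and one of the cycles. So Menger's Theorem gives $\Gamma_i$.

Let $\Gamma$ be the union of the links, the comb and the forests $\Gamma_i$. Every cycle of $\Gamma$ uses edges of two different forests $\Gamma_i$, so $\Gamma$ has no triangle. We can therefore assign each flap in $U$ to an attachment in $S$ that is incident with every edge of $\Gamma$ between attachments of the flap. No edge of $\Gamma$ has both ends in $\base(X_i)$. So if $\overline X_i$ has a vertex outside $X_i$ (there is at most one), we may and do assign the flap met by $X_i$ to that vertex.

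For $v\in S$, let $v^*$ be the connected subset of $U$ formed by $v$ and the flaps assigned to it. These sets are pairwise disjoint. If $uv\in E(\Gamma)$, then $u^*$ and $v^*$ are adjacent in $H$. If $v\in\overline X_i$, then $v^*$ meets $X_i$. We describe the gadgets in $\Gamma$, with each vertex $v$ standing for $v^*$.
\begin{itemize}
\item For $(Y_0,\tau_3)$, the sets $v^*$ with $v\in S_i$ cover $U(W_i)$, which is adjacent to every vertex of $Y_0$ by homogeneity. A batch of $c+1$ consecutive sets $S_i$, with the links between them, gives a model of $\Tower2$. Cut the comb, without the vertices $z_i$, into consecutive connected parts, one adjacent to all the vertices $z_i$ of each batch. Apply Lemma~\ref{Tracks} with $q=1$.
\item For a triple $(Y,\sigma,1)$, the vertex of $\overline X_i$ and the pendant copies of $(X_i,\sigma)$ give a model of $\Tower{1\sigma}$ whose branch sets are adjacent to every vertex of $Y$. Take $c$ of these.
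\item For a triple $(Y,\sigma,2)$, take a batch of $c$ consecutive subwalls. The paths of the forests $\Gamma_i$ that end at $x_i$ and $y_i$, with the links inside the batch, form $c+1$ disjoint paths. Each $X_i$ meets two consecutive ones. With the pendant copies, they give a model of $\Tower{2\sigma}$. Each branch set meets or is complete to some $X_i$, so it is adjacent to every vertex of $Y$. Take $c$ batches.
\item For a triple $(Y,\sigma,3)$, build models of $\Tower{2\sigma}$ in the same way. Extend the comb by the paths of the forests $\Gamma_i$ that end at $z_i$. Cut it into consecutive connected parts, one meeting all the cliques $X_i$ of each batch. This part is adjacent to every branch set of the model of its batch. Apply Lemma~\ref{Tracks} with $q=1$.
\end{itemize}
Each gadget needs at most $c(c+1)^2$ subwalls, and only the links and the part of the comb between them. So the gadgets are disjoint, which proves (R1).
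\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finding a Reducible Set}
\label{Finding}

It remains to find a small piece to which Lemma~\ref{Strip} or Lemma~\ref{Wall} applies. We use two rounds of recursive separation, in the style of Frederickson~\cite{Frederickson} and of Fomin, Lokshtanov, Raman and Saurabh~\cite{FLRS}.

\begin{lem}
\label{Pieces}
For every $\lambda\in\N$ there exists $w\in\N$ such that for every $M\in\N$ there exists $s\in\N$ with the following property. Every $K_t$-minor-free graph $H$ with more than $s$ vertices has a piece $(V,\partial)$ with $|V|\leq s$ such that either
\begin{enumerate}[\rm(i)]
\item $|V|>M$, $|\partial|\leq w$ and $\tw(H[V])<w$; or
\item $\tw(H[V])\geq\lambda\sqrt{|\partial|+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem~\ref{Grid}, there is an integer $\mu\geq3\lambda$ such that every $K_t$-minor-free graph with $n\geq1$ vertices has treewidth at most $\mu\sqrt n-1$. Let $w:=147\mu^2$ and $s:=3(12M\mu)^2$. Suppose that $H$ has no piece as required.

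We first describe how to split a piece $(V,\partial)$ with respect to $X\in\{V,\partial\}$. Let $x:=|X|$, and assume that $x>9\mu^2$ and $\tw(H[V])+1\leq\mu\sqrt x$. By the standard separator lemma for treewidth~\cite{RS2}, $H[V]$ has a separation $(V_1,V_2)$ of order at most $\mu\sqrt x$ with $|X\setminus V_i|\leq\frac23x$ for $i=1,2$. With $\partial_i:=(\partial\cap V_i)\cup(V_1\cap V_2)$, each $(V_i,\partial_i)$ is a piece. Let $x_i$ be $|V_i|$ or $|\partial_i|$, according to the choice of $X$. Then $\frac13x\leq x_i\leq\frac23x+\mu\sqrt x<x$ and $x_1+x_2\geq x$. Hence
\begin{equation}
\label{Split}
\sqrt{x_1}+\sqrt{x_2}\geq\tfrac43\sqrt x\qquad\text{and}\qquad|\partial_1|+|\partial_2|\leq|\partial|+2\mu\sqrt x.
\end{equation}

Consider a piece with $|V|\leq s$, and let $b:=|\partial|$. If $b\leq w$, then $\tw(H[V])<w$ since (ii) fails, and so $|V|\leq M$ since (i) fails. We claim that if $b\geq w/3$, then
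$$|V|\leq M(b-6\mu\sqrt b).$$
For $b\leq w$ this holds because $b-6\mu\sqrt b\geq1$. For $b>w$, the failure of (ii) gives $\tw(H[V])+1\leq\mu\sqrt b$, so we can split with respect to $\partial$. Induction on $b$ and \eqref{Split} give $|V|\leq M(b+2\mu\sqrt b-8\mu\sqrt b)$, as claimed. In particular, every piece with $M<|V|\leq s$ has $|V|\leq M|\partial|$.

Next we claim that every piece with $n:=|V|\geq s/3$ satisfies
$$n+12M\mu\sqrt n\leq2M|\partial|.$$
If $n\leq s$, then the left side is at most $2n\leq2M|\partial|$. If $n>s$, split with respect to $V$. Induction on $n$ and \eqref{Split} give $n+16M\mu\sqrt n\leq2M(|\partial|+2\mu\sqrt n)$, as claimed. The piece $(V(H),\emptyset)$ now gives a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Key}]
Take $\lambda$ from Lemma~\ref{Wall}, then $w$ from Lemma~\ref{Pieces}, and then $m$ from Lemma~\ref{Strip} with $p=2w$. Let $M:=w2^m$, and take $s$ from Lemma~\ref{Pieces}. Let $(H,\DD)$ be a clean system with more than $s$ vertices. Then $H$ is $K_t$-minor-free, so Lemma~\ref{Pieces} gives a piece $(V,\partial)$. In case (ii), apply Lemma~\ref{Wall}.

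In case (i), take a rooted tree-decomposition of $H[V\setminus\partial]$ with bags of size at most $w$, in which each node has at most two children. For a node $x$, let $C_x$ be the set of vertices that appear only in the bags of $x$ and its descendants. Each vertex of $N_H(C_x)$ is in $\partial$ or in the bag of $x$. So $|N_H(C_x)|\leq2w$ and $N_H[C_x]\subseteq V$.

Let $\ell(x)$ be the maximum number of distinct sets $C_y$ along a path from $x$ down to a leaf. The set $C_x$ is covered by the bag of $x$ and the sets $C_y$ of its children $y$. Either some child has $C_y=C_x$, or every child has $\ell(y)<\ell(x)$. By induction, $|C_x|\leq w(2^{\ell(x)}-1)$. At the root, $|C_x|=|V\setminus\partial|>w(2^m-1)$. So there is a chain of length $m$ and order $2w$, and Lemma~\ref{Strip} applies.
\end{proof}

This completes the proof of Theorems~\ref{Main} and~\ref{Technical}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
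\section{Consequences}
\label{Consequences}

\begin{proof}[Proof of Corollary~\ref{ConjTrue}]
If $\GG$ meets $\XX_{k,c}$ for every $c$, then $\cchi(\GG)>k$, as shown in \cite{NSSW19}. For the converse, by Theorem~\ref{Technical} it suffices to prove the following: for every word $\sigma$ with $\wt\sigma\geq2$ and every $c$, the tower $\Tower{\sigma,c'}$ contains a member of $\XX_{\wt\sigma-1,c}$ as a subgraph whenever $c'$ is large enough.

The towers $\Tower{2,c}$ and $\Tower{11,c}$ belong to $\XX_{1,c}$, and $\Tower{12,c}$ belongs to $\XX_{2,c}$. Every other word of weight at least 2 is obtained from one of these three by appending letters. For non-empty $\sigma$, the tower $\Tower{\sigma1,c'}$ is obtained from $\Tower{\sigma,c'}$ by adding $c'$ new vertices complete to each $\wt\sigma$-clique. Similarly, $\Tower{\sigma2,c'}$ is obtained by adding $c'$ new paths with $c'$ edges complete to each $\wt\sigma$-clique. For large $c'$, these steps include the second and third operations in the definition of the sets $\XX_{k,c}$. The statement follows by induction on the length of $\sigma$.
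\end{proof}

\begin{proof}[Proof of Corollary~\ref{General}]
(a) The tower $\Tower{\sigma,c}$ has a path-decomposition with bags of size at most $\wt\sigma$. To see this, concatenate decompositions of the attached copies, in spine order if there is a spine, and add the root or the ends of the relevant spine edge to each bag. Now choose $\sigma$ attaining $\tn(\GG)$, and take the class of all minors of the towers $\Tower{\sigma,c}$.

(b) By Theorem~\ref{Main}, some word $\sigma$ of weight $k+1$ has $\Tower{\sigma,c}\in\GG$ for all $c$. By induction on the length of the word, a tower of a non-empty word $\tau$ has $O(c^{\wt\tau-1})$ vertices. So $\Tower{\sigma,2\eta}$ has $O(\eta^k)$ vertices, and it has no $k$-colouring with clustering $\eta$.

(c) Suppose that a non-null graph $H$ has a model in $\Tower{\sigma,c}$, and let $n:=|V(H)|+2|E(H)|$. We show that $H$ is a minor of $\Tower{\sigma,2n}$. Mark one vertex in each branch set and, for each edge of $H$, the ends of one edge between the corresponding branch sets. Deleting a set of unmarked vertices and making its neighbourhood a clique leaves a model of $H$.

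First delete every attached copy, at any depth of the construction, that has no marked vertex. The neighbourhood of such a copy is already a clique. At most $n$ copies remain at each root or spine edge. In each remaining spine, at most $2n$ vertices are marked or are ends of an edge with a remaining copy. Delete each maximal subpath of other spine vertices. Making its neighbourhood a clique adds at most the edge between its two neighbours on the spine. The result is a subgraph of $\Tower{\sigma,2n}$ that has an $H$-minor.

Given the excluded minors of $\GG$, one can therefore decide whether $\Tower{\sigma,c}\in\GG$ for all $c$. If $H$ is one of them, then only words of weight less than $|V(H)|$ can qualify. So $\tn(\GG)$ is computable, and it equals $\cchi(\GG)$ by Theorem~\ref{Main}.
\end{proof}

\end{document}
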